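# Exotic spheres exist in all sufficiently large dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every sufficiently large $n$, the cokernel of $J$ in the $n$-th stable stem has $p$-torsion for $\gg n^{1/5}/\log n$ different primes $p$. Hence only finitely many spheres have a unique smooth structure, and only finitely many positive stable stems vanish. Moreover, every sufficiently large dimension contains an exotic sphere that bounds no parallelizable manifold.

## 1. Introduction

Let $\Theta_n$ be the group of homotopy $n$-spheres, and $bP_{n+1}$ the subgroup of those that bound parallelizable manifolds. For $n\ge5$, Kervaire and Milnor [KM] identify $\Theta_n/bP_{n+1}$ with a subgroup of index at most $2$ in $\operatorname{coker}J_n$. A sphere outside $bP_{n+1}$ is called *very exotic*.

Wang and Xu [WX, Conjecture 1.17] conjectured that for $n\ge 5$ the sphere $S^n$ has a unique smooth structure only when $n=5,6,12,56,61$. Bhattacharya, Bobkova and Quigley [BBQ] conjectured that very exotic spheres exist in every dimension $n\geq5$ except these and $11,27,43$.

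The best previous results are as follows.

- The Wang–Xu conjecture holds for odd $n$, by work of Kervaire–Milnor, Browder, Hill–Hopkins–Ravenel and Wang–Xu (see [WX]). It holds for $n<140$ by [BHHM].
- Exotic spheres exist in more than half of the even dimensions [BHHM, BMQ]. Very exotic spheres exist in more than half of all dimensions [BBQ].
- Carrick and Davies [CD] add further congruence classes modulo $192$ to both results.

See [BQ] for a recent summary. Hou, Kong and Xu [HKX] use beta families at all primes to show that $\mathbb{CP}^n$ has an exotic smooth structure for a set of $n$ of density one. To my knowledge, even the density one statement was open for spheres. We prove both conjectures up to finitely many exceptions.

**Theorem A.** *There are constants $c_0>0$ and $n_0$ such that, for every $n\ge n_0$, at least $c_0n^{1/5}/\log n$ primes in $[11n^{1/5},13n^{1/5}]$ divide $|\operatorname{coker}J_n|$.*

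**Corollary.** *There is $c_1>0$ such that $|\Theta_n/bP_{n+1}|\ge\exp(c_1n^{1/5})$ for all large $n$. In particular, very exotic spheres exist in all but finitely many dimensions.*

The constant $n_0$ given by the proof is very large, and the exact lists of exceptions remain open.

Theorem A comes from a five-parameter family of elements. At a large prime $p$, this family occupies a proportion of the stems below $p^5$ that is bounded away from zero independently of $p$.

**Theorem B.** *Let $p>10^5$ be prime and $q=2p-2$. Let $a,c,e,T_0,T_1$ be integers with*
$$1\le a,c,e,T_1\le p/10^4,\qquad c\ge 7e+9,\qquad p/200\le T_0\le p/100 .$$
*Put $T=T_0+pT_1$ and*
$$N=T(p^2+p+1)+ep^3+(a+7e+7)p+6e+5-c,\qquad s=2(a+c+2e)+5 .$$
*Then there is $\theta\in\pi_{qN-s}(S)_{(p)}$ with $\alpha_1\theta\ne0$.*

Sections 2 and 3 prove a nonvanishing theorem in the Adams–Novikov $E_2$-term, using an explicit commutative model. Sections 4–7 realize the class in homotopy. The main construction shows that $\beta_1^cv_3^T$ lifts modulo $v_2^{c+1}$, with suitable coefficients, however large $T$ is. Section 8 shows that every large integer is one of the resulting stems for many primes $p$.

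**Conventions.** In Sections 2–7, $p>10^5$ and everything is $p$-local. Internal degrees are measured in units of $q$, and
$$H^{s,N}(M)=\operatorname{Ext}^{s,qN}_{BP_*BP}(BP_*,M).$$
Put $A_\infty=BP_*/(p,v_1)$ and $A_j=A_\infty/v_2^j$. Let $\delta:H^s(A_j)\to H^{s+1}(A_\infty)$ be the connecting map. The symbol $\doteq$ means equality up to a unit of $\mathbb F_p$. Standard facts about $BP$ are taken from [R].

## 2. A commutative model for part of the $E_2$-term

### 2.1. A May filtration

For $0\le i<k$, let $h_{ik}$ be the cochain $t_{k-i}^{p^i}$. For $1\le i<k$, let
$$X_{ik}=\tfrac1p\big(x^{p^i}+y^{p^i}-(x+y)^{p^i}\big),\qquad x=t_{k-i}\otimes1,\quad y=1\otimes t_{k-i}.$$
These are usually called $h_{k-i,i}$ and $b_{k-i,i-1}$. Both have internal degree $p^i+\dots+p^{k-1}$. The classes $h_{01}$ and $X_{12}$ detect $\alpha_1$ and $\beta_1$.

Choose $K$ larger than $p^4$ and than the internal degree under consideration. Filter the cobar complex multiplicatively by giving $v_k$ and $t_k$ *size* $K^k$. Modulo $p$, both $\eta_Rv_k-v_k$ and the nonprimitive part of $\Delta t_k$ involve only generators of index less than $k$. They therefore have smaller size. For $1\le j\le\infty$ we obtain a spectral sequence
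$$E_1=A_j\otimes\Lambda(h_{ik})\otimes\mathbb F_p[X_{ik}]\ \Longrightarrow\ H^{*,*}(A_j).\tag{1}$$
It gives the usual vanishing line, which also holds for $BP_*$:
$$H^{s,N}=0\quad\text{if } N<p\lfloor s/2\rfloor.\tag{2}$$

### 2.2. The model

Let $\mathcal K$ be the free graded commutative $\mathbb F_p$-algebra on the following generators:

- $v_2,v_3,v_4,U$ in degree $0$;
- $h_{ik}$, for $0\le i<k\le4$, in degree $1$;
- $X_{ik}$, for $1\le i<k\le4$, in degree $2$.

Form the rows $v=(0,v_2,v_3,v_4)$, $h=(h_{01},\dots,h_{04})$ and $\mathbf e=(0,0,0,1)$. Form the strictly upper triangular matrices $H=(h_{ik})$ and $X=(X_{ik})$, with indices $1,\dots,4$. Define
$$dU=0,\quad dv=vH-Uh_{01}\mathbf e,\quad dh=-hH-vX,\quad dH=-H^2,\quad dX=XH-HX.\tag{3}$$
Since $\mathbf eH=\mathbf eX=0$, we have $d^2=0$. The nonzero differentials of generators are
$$\begin{aligned}
dv_3&=v_2h_{23}, & dv_4&=v_2h_{24}+v_3h_{34}-Uh_{01},\\
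dh_{02}&=-h_{01}h_{12}, & dh_{03}&=-h_{01}h_{13}-h_{02}h_{23}-v_2X_{23},\\
dh_{13}&=-h_{12}h_{23}, & dh_{04}&=-h_{01}h_{14}-h_{02}h_{24}-h_{03}h_{34}-v_2X_{24}-v_3X_{34},\\
dh_{24}&=-h_{23}h_{34}, & dh_{14}&=-h_{12}h_{24}-h_{13}h_{34},\\
dX_{13}&=X_{12}h_{23}-h_{12}X_{23}, & dX_{14}&=X_{12}h_{24}+X_{13}h_{34}-h_{12}X_{24}-h_{13}X_{34},\\
dX_{24}&=X_{23}h_{34}-h_{23}X_{34}.
\end{aligned}$$

We grade $\mathcal K$ by *weights* $\mathbf n=(n_0,n_1,n_2,n_3)$. The weight of $h_{ik}$ and of $X_{ik}$ has ones in positions $i,\dots,k-1$ and zeros elsewhere. The generators $v_k$ and $U$ have the weights of $h_{0k}$ and $h_{14}$, respectively. The differential preserves weight.

Put $N(\mathbf n)=\sum n_ip^i$ and $|\mathbf n|=\sum n_i$. Call $\mathbf n$ *good* if
$$0\le n_i\le p/50\ \text{ for all } i,\qquad n_2\ge p/200,\qquad n_3\le p/1000.$$

**Proposition 2.1.** *Let $1\le j\le p/2$. For $3|\mathbf n|<p$ there are maps*
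$$I:H^s(\mathcal K/v_2^j)_{\mathbf n}\to H^{s,N(\mathbf n)}(A_j).$$
*They are compatible with changing $j$ and are multiplicative within this range of weights. They send $U$ to $v_3^p$, and send $v_2,h_{01},X_{12},X_{23},X_{34}$ to the classes with those names.*

*If $\mathbf n$ is good or equals $(1,2,0,0)$, then $I$ is an isomorphism for $s\le p/1000-1$.*

The proof uses Whitney–Sullivan polynomial forms. Their degrees are bounded in order to control denominators, an idea from tame homotopy theory [CP].

*Proof.* **Step 1: structure formulas.** Let $C^\bullet$ be the cosimplicial ring whose normalization is the cobar complex of $A_j$. In this proof, $a\le b\le c\le f$ denote vertices of a simplex. The ring $C^n$ contains elements $v_k(a)$ and $t_k(ab)$. Put
$$\mathbf v_a=(0,v_2,v_3,v_4)(a),\qquad \mathbf t_{ab}=(t_1,\dots,t_4)(ab),\qquad G_{ab}=\big(t_{k-i}(ab)^{p^i}\big)_{1\le i\le k\le4}.$$

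Let $\mathfrak a=(p,v_1,v_2)$. In the integral cobar complex, $G_{ab}G_{bc}-G_{ac}$ has entries in $(p)+\mathfrak a^p$. Write it as $pB_{abc}$ modulo $\mathfrak a^p$. Since $(\mathfrak a^p:p)=\mathfrak a^{p-1}$, this defines a strictly upper triangular matrix $B$ of normalized $2$-cochains over $A_j$. In $C^\bullet$ we have
$$\begin{gathered}
G_{ac}=G_{ab}G_{bc},\qquad \mathbf v_b=\mathbf v_aG_{ab}-v_3^pt_1(ab)\mathbf e,\\
\mathbf t_{ac}=\mathbf t_{ab}G_{bc}+\mathbf t_{bc}+\mathbf v_aB_{abc},\qquad
B_{acf}+B_{abc}G_{cf}=B_{abf}+G_{ab}B_{bcf}.
\end{gathered}\tag{4}$$

The first identity is immediate. The second is the formula $\sum^Ft_i\eta_R(v_k)^{p^i}=\sum^Fv_it_k^{p^i}$ modulo $(p,v_1,v_2^p)$. The third follows from
$$\sum\ell_i\Delta(t_k)^{p^i}=\sum\ell_it_k^{p^i}\otimes t_l^{p^{i+k}},$$
where $\ell_1=0$, $\ell_2=v_2/p$ and $\ell_3=v_3/p$ modulo $v_1$. The fourth comes from expanding $G_{ab}G_{bc}G_{cf}$ integrally in two ways and dividing by $p$.

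**Step 2: integration.** Let $\Omega_n$ be the algebra of polynomial forms over $\mathbb F_p$ on the $n$-simplex, with barycentric coordinates $x_a$. Let $F_D\Omega_n$ consist of the forms of degree at most $D$, where each $x_a$ and each $dx_a$ counts once.

Let $\Omega(C)$ be the commutative dga of simplicially compatible families in $\Omega_n\otimes C^n$. Integration on $F_D$ involves only denominators dividing $D!$. For $D<p$, Stokes' formula therefore gives a chain map $\int$ from $F_D\Omega(C)$ to the cobar complex.

If $D+D'<p$, this map is multiplicative in cohomology on closed forms of degrees $D$ and $D'$. To see this, put $M_n=F_D\Omega_n\otimes F_{D'}\Omega_n$. The Euler homotopy shows that $H^*M_n=\mathbb F_p$, so the normalized total complex of $M_\bullet$ has cohomology $\mathbb F_p$. Its linear dual is the complex of simplicial maps from $M_\bullet$ to the normalized cochains on $\Delta^\bullet$. The two maps $\int\omega\omega'$ and $\int\omega\cup\int\omega'$ agree on $1\otimes1$, so they are naturally homotopic. Tensoring the homotopy with $C^\bullet$ proves the claim.

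**Step 3: the forms.** Put $G_{ba}=G_{ab}^{-1}$ and $g_a=\sum_bx_bG_{ab}$, the sum being over all vertices. Then $g_a=G_{ab}g_b$. Use the Whitney forms
$$\omega_{ab}=x_adx_b-x_bdx_a,\qquad \omega_{abc}=2(x_adx_bdx_c-x_bdx_adx_c+x_cdx_adx_b).$$
Define elements of $\Omega(C)$ by $U=v_3^p$ and
$$H=g_a^{-1}dg_a,\quad v=\sum_ax_a\mathbf v_ag_a,\quad h=\sum_{a<b}\omega_{ab}\mathbf t_{ab}g_b,\quad X=\sum_{a<b<c}\omega_{abc}\,g_a^{-1}B_{abc}g_c.$$
The form $H$ is independent of $a$, and $dH=-H^2$.

Let $\mathrm{Wh}$ be the Whitney chain map from cochains to forms, and put $g=g_0$. Then
$$v=\mathrm{Wh}(\mathbf v_aG_{a0})\,g,\qquad h=\mathrm{Wh}(\mathbf t_{ab}G_{b0})\,g,\qquad X=g^{-1}\,\mathrm{Wh}(G_{0a}B_{abc}G_{c0})\,g.$$
By (4), the coboundaries of these three cochains are $-v_3^pt_1(ab)\mathbf e$, $\ -\mathbf v_aB_{abc}G_{c0}$, and $0$. Also $vg_a^{-1}-\mathbf v_a$ is a multiple of $\mathbf e$, and $\mathbf eB=0$. Hence $vX=\sum\omega_{abc}\mathbf v_aB_{abc}g_c$. These identities give (3).

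We thus have a dga map $\mathcal K/v_2^j\to\Omega(C)$ that sends weight $\mathbf n$ into $F_{3|\mathbf n|}$. Define $I$ by composing it with $\int$.

**Step 4: comparison.** Give each generator of $\mathcal K$ the size of the cochain it names, with $U$ naming $v_3^p$. The differential of $\mathcal K$ lowers size. The leading term of each form in Step 3 is the Whitney form of the corresponding cochain. Apply Step 2 to the associated graded of $C^\bullet$. It shows that $I$ sends each monomial to the corresponding monomial in (1).

It therefore suffices to check that this is a bijection on monomials of cohomological degree at most $p/1000$. This is immediate for $(1,2,0,0)$. Suppose $\mathbf n$ is good. Injectivity holds because the exponent of $v_3$ in weight $\mathbf n$ is less than $p$.

For surjectivity, take a monomial of (1) of internal degree $N(\mathbf n)<p^4$. Write its power of $v_3$ as $v_3^kU^l$ with $0\le k<p$, and let $\mathbf n'$ be the resulting weight. Apart from $v_2$ and $v_3^k$, it has at most $n_3+p/1000\le p/500$ factors. So
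$$n_0',n_1'\le p/2+k+p/500,\qquad k\le n_2'\le k+p/500.$$
The carry $\kappa$ into the $p^2$ digit of $N(\mathbf n')$ is at most $2$. Hence $n_2'+\kappa<p+n_2$, which forces $n_2'+\kappa=n_2$. Thus $k\le p/50$, there are no carries at all, and $\mathbf n'=\mathbf n$. ∎

The cocycle $v_2X_{23}$ is cohomologous to $-h_{01}h_{13}-h_{02}h_{23}$, whose cube is zero. Therefore
$$v_2^3X_{23}^3=0\quad\text{in }H^{*,*}(A_j)\text{ for } j\le p/2.\tag{5}$$

## 3. Algebraic nonvanishing

From here through Section 7, the parameters are as in Theorem B, and $j=c+1$.

Setting $t_1^p=t_2=t_3=\dots=0$ restricts the coaction on $A_j$ to an action of $\mathbb G=\operatorname{Spec}\mathbb F_p[t_1]/t_1^p$. A $\mathbb G$-module is a module over $\mathbb F_p[u]/u^p$, with $u$ primitive. Here $uv_2=uv_3=0$ and $uv_4=-v_3^p$.

Suppose $u^{\lfloor p/3\rfloor}=0$ on the modules and in the degrees concerned. The periodic resolution then gives two facts.

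- $H^{2i}(\mathbb G;M)=(\ker u)X_{12}^i$, with the evident products.
- The product of two odd-dimensional classes is zero, since it is a combination of terms $u^im\otimes u^lm'$ with $i+l=p-2$.

This applies to $A_j$ in internal degrees below $p^4/10$. In that range, restrict to $\mathbb G$ and put $v_4=0$ and $X_{12}=1$. This defines a multiplicative map
$$\varphi:H^{\mathrm{even},*}(A_j)\to\mathbb F_p[v_2,v_3]/v_2^j.$$

**Proposition 3.1.** *Let $\xi\in H^{2c,*}(A_j)$ have the internal degree of $v_2^6v_3^TX_{12}^c$. Suppose the coefficient of $v_2^6v_3^T$ in $\varphi(\xi)$ is nonzero. Let $E$ be the cocycle*
$$E=h_{01}h_{02}h_{12}\,v_2^{6e}X_{12}^{a+e+2}X_{34}^e .$$
*Then $\delta(I(E)\,\xi)\ne0$.*

*Proof.* **Step 1: a test map.** Let $\mathcal E=\Lambda(\alpha,\beta,\gamma)$, with $d\alpha=d\beta=0$ and $d\gamma=-\alpha\beta$. Its only boundaries are the multiples of $\alpha\beta$. Define a parity-preserving algebra map $\psi:v_2^{-1}\mathcal K\to\mathcal E$ by
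$$\begin{gathered}
v_2,v_3,U,X_{12},X_{34}\mapsto1,\qquad h_{01}\mapsto\alpha,\qquad h_{12},h_{34}\mapsto\beta,\qquad h_{02}\mapsto\gamma,\\
h_{24}\mapsto\alpha-\beta,\qquad h_{13}\mapsto\alpha+\alpha\beta\gamma,\qquad X_{24}\mapsto-1-\gamma(\alpha-\beta).
\end{gathered}$$
All other generators go to zero.

The map $\psi$ commutes with $d$. The checks that are not immediate are those for $v_4$, $h_{04}$, $h_{14}$ and $X_{14}$. They read
$$\begin{gathered}
(\alpha-\beta)+\beta-\alpha=0,\qquad \gamma(\alpha-\beta)+\psi(X_{24})+1=0,\\
\beta(\alpha-\beta)+(\alpha+\alpha\beta\gamma)\beta=0,\qquad (\alpha-\beta)+(\beta+\beta\gamma\alpha)-(\alpha+\alpha\beta\gamma)=0.
\end{gathered}$$
In particular, $\psi$ kills every boundary of odd degree.

**Step 2: its value.** The weight of $v_2^6v_3^{T_0}U^{T_1}X_{12}^c$ is good. So $\xi=I(Z)$ for some $Z\in\mathcal K$ of this weight that is a cocycle modulo $v_2^j$. Let $\lambda$ be the coefficient of that monomial in $Z$.

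On restriction to $\mathbb G$, the matrix $G$ becomes the identity. All entries of $B$ except $B_{12}$ vanish: $B_{23}$ and $B_{34}$ by their formulas, and the others for degree reasons. So all forms $h_{ik}$ and $X_{ik}$ except $h_{01}$ and $X_{12}$ restrict to zero. In the corresponding quotient of $\mathcal K/v_2^j$ we have $dv_4=-Uh_{01}$, so the image of the cocycle $Z$ does not involve $v_4$. It follows that $\varphi(\xi)=\lambda v_2^6v_3^T$. Thus $\lambda\ne0$.

A monomial of $Z$ that contributes to the constant term of $\psi(Z)$ involves only $v_2,v_3,U,X_{12},X_{24},X_{34}$. Write $\#$ for an exponent. Its weight and degree give
$$\#X_{12}+\#U=c+T_1,\quad \#X_{24}+\#X_{34}+\#U=T_1,\quad \#X_{12}+\#X_{24}+\#X_{34}=c.$$
These equations force $\#X_{24}=\#X_{34}=0$. So the constant term is $\lambda$, and
$$\psi(EZ)=-\lambda\,\alpha\beta\gamma\ne0.\tag{6}$$

The element $EZ$ has odd degree $s'=2(a+c+2e)+7\le p/1000-1$. It has the good weight
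$$\mathbf n=(T_0+6e+8,\ \ T_0+T_1+a+c+7e+10,\ \ T_0+T_1,\ \ T_1+e).$$

**Step 3: $\psi$ kills the multiples of $v_2^j$ in weight $\mathbf n$.** Consider the additive function $n_0-n_2+n_3$. It equals $7e+8$ on $\mathbf n$ and $1$ on $v_2$. It is nonnegative on every generator not killed by $\psi$, except for the exterior generator $h_{13}$, where it is $-1$. So a monomial not killed by $\psi$ has $\#v_2\le7e+9<j$.

**Step 4: $\psi$ kills the cocycles of $\mathcal K$ of weight $\mathbf n$ and degree $s'$.** We show that they bound in $v_2^{-1}\mathcal K$. The function $n_2-n_3$ is $1$ on $v_3$ and $0$ on $v_2,v_4,U$. It is at most $1$ in absolute value on the other generators. So every monomial of this weight and degree satisfies
$$1\le n_2-n_3-s'\le\#v_3\le n_2-n_3+s'\le p-2.$$
The only part of $d$ that lowers $\#v_3$ is $v_2h_{23}\,\partial/\partial v_3$. With $v_2$ inverted, this differential is exact in the displayed range of exponents. We can therefore subtract a boundary from a nonzero cocycle so as to raise its least exponent of $v_3$. After finitely many steps it becomes zero.

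**Step 5: conclusion.** Suppose $\delta(I(E)\xi)=0$. Then $I(EZ)$ lifts to $H^{s'}(A_\infty)$, and hence to $H^{s'}(A_{(p-1)/2})$. No monomial of weight $\mathbf n$ is divisible by $v_2^{(p-1)/2}$. So, by Proposition 2.1, $EZ$ is the sum of a cocycle of $\mathcal K$ and a multiple of $v_2^j$. Steps 3 and 4 give $\psi(EZ)=0$, contradicting (6). ∎

## 4. Topological preliminaries

### 4.1. Results we quote

Let $V=V(1)$. It has cells in dimensions $0,1,q+1,q+2$. Let $\pi:V\to S^{q+2}$ be the projection. Let $L$ be the cofiber of $\alpha_1$, so that the $(q+1)$-skeleton of $\overline V=V/S^0$ is $\Sigma L$.

By Smith [Sm] and Toda [To], $V$ has a $v_2$-self-map $w$. We also write $w$ for its restriction to the bottom cell. Let $W_i$ be the cofiber of $w^i$, so that $BP_*W_i=A_i$. By [To] there is $x\in\pi_*W_1$ with Hurewicz image $v_3$.

Put $W=W_j$, $\beta_i=\pi(w^i)$ and $b=\beta_1$. We also write $\delta$ for the connecting maps from $W_i$ to $V$. We need three groups from Toda's low-dimensional calculation [R, §4.4]:
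$$\pi_{(p^2-1)q-3}S=\mathbb F_p\{\alpha_1\beta_{p-1}\},\qquad \pi_{(p^2-1)q-2}S=\mathbb F_p\{b^p\},\qquad \pi_{p^2q-2}S=0.\tag{7}$$

We track filtrations with $BP$-synthetic spectra [P]. There is a lax symmetric monoidal embedding $\nu$ of spectra into synthetic spectra. There are also two symmetric monoidal functors that preserve colimits:

- *realization* (inverting $\tau$), with values in spectra, which sends $\nu Z$ to $Z$;
- *reduction* (modulo $\tau$), with values in the derived category of comodules, which sends $\nu Z$ to $BP_*Z$.

The $\tau$-Bockstein spectral sequence is the Adams–Novikov spectral sequence [BHS, Theorem 9.19]. A map $\Sigma^{-s}\nu S^{qN}\to Z$ has stem $qN-s$ and filtration $s$. Sparseness and convergence have the following standard consequences.

**(S1)** Suppose $Z$ is a finite iterated extension of objects $\Sigma^{-i}\nu(\Sigma^{qk}Z')$, where $i\ge0$ and $Z'$ is $S$, $V$ or some $W_l$. For $0\le s<q$, every class $f$ in stem $qN-s$ of the realization has a unique lift of filtration $s$.

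We write $\langle f\rangle$ for the reduction of this lift; it may be zero. In filtrations below $q$, the operation $\langle-\rangle$ respects products and connecting maps, up to sign.

**(S2)** Suppose a class of filtration $s$ in a finite synthetic spectrum has zero reduction. If the reduction of that spectrum vanishes in the same stem in all higher filtrations, then the class realizes to zero.

### 4.2. Ring structures

**Lemma 4.1.** *The spectra $V$ and $W_i$, for $i\le p/10$, are homotopy commutative and associative rings, and the reduction maps between them are ring maps. Let $Z$ be a smash product of at most three of them. A map from $Z$ or $\Sigma^{|w|}Z$ to one of them is determined by its restriction to the bottom cell.*

*Proof.* All the cells involved have dimension less than $p^2q/2$. By (2), in this range the targets have Adams–Novikov filtration less than $q-9$. So their homotopy vanishes in stems congruent to $1,\dots,9$ modulo $q$. In stems divisible by $q$, it is detected by the $BP$-Hurewicz map.

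Every cell of $Z$ except the bottom one has dimension congruent to one of $1,\dots,9$. This proves uniqueness. It also shows that the obstructions to extending the unit over $Z$ are detected in $BP$-homology.

Those obstructions lie in the image of $\ker(BP_*\to BP_*Z)$. The Künneth spectral sequence collapses by sparseness, so this kernel is the sum of the ideals defining the factors. Hence the multiplications exist. Uniqueness gives all the required identities. ∎

The next lemma lets us pass from $V$ to the sphere. For $f\in\pi_*V$, let $f_L$ and $f_R$ be its two images in $\pi_*(V\otimes V)$. Put
$$Df=(1\otimes\pi)f_R,\qquad \kappa=w_R-w_L,\qquad k=(1\otimes\pi)\kappa^2=\beta_2-2bw.$$
Thus $Df$ is the image of $\pi(f)$ in $\pi_*V$.

**Lemma 4.2.** *We have $\kappa^3=0$, and hence $w_L^p=w_R^p$ and $D(w^p)=0$. For every $f\in\pi_*V$,*
$$k\cdot D(kf)=-2b^2kf.\tag{8}$$
*The image of $\langle k\rangle$ in $H^2(A_j)$ is a unit multiple of $I(h_{02}h_{12})$.*

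*Proof.* The difference of the two maps $V\to V\otimes V$ factors through $\overline V$. The cells of $\overline V^{\otimes3}$ have dimensions congruent to $3,\dots,6$ modulo $q$. By the preceding proof, $\pi_*(V\otimes V)$ vanishes in these dimensions. So every product of three differences $f_R-f_L$ is zero. In particular $\kappa^3=0$.

By definition, $k_R=k_L-2b\kappa$. In $\pi_*(V^{\otimes3})$, with subscripts denoting pairs of factors,
$$0=\kappa_{13}^3=(\kappa_{12}+\kappa_{23})^3=3\kappa_{12}^2\kappa_{23}+3\kappa_{12}\kappa_{23}^2 .$$
Applying $\pi$ to the last factor gives $b\kappa^2+\kappa k_R=0$, that is, $k_L\kappa=b\kappa^2$. Hence $k_L\kappa^2=0$, and applying $1\otimes\pi$ gives $k^2=0$. Therefore
$$k_L(kf)_R=-2b^2\kappa^2f_R=-2b^2\kappa^2f_L.$$
Applying $1\otimes\pi$ gives (8).

By Proposition 2.1 in weight $(1,2,0,0)$, the image of $\langle k\rangle$ is a combination of $v_2X_{12}$ and $I(h_{02}h_{12})$. Applying $\varphi$ to $k^2=0$ shows that the first coefficient vanishes.

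Since $Dk=-2b^2\ne0$, we have $k\neq0$. In its stem, $\pi_*V=\pi_*W$, and by (2) only filtration $2$ occurs. So the second coefficient is nonzero. ∎

## 5. Lifting large powers of $v_3$

**Lemma 5.1.** *Let $K=\Sigma^{(p^2-1)q-2}L$. There is a map $\epsilon:K\to S$, with cofiber $Y$, such that:*

1. *the composite $w^3\epsilon:\Sigma^{3|w|}K\to W$ is null;*
2. *the image of $bx$ in $\pi_*(Y\otimes W_1)$ lifts to $\pi_*(Y\otimes W)$.*

*Moreover, $w^3b^p=0$ in $\pi_*W$.*

*Proof.* The class $\delta x\in\pi_{p^2q-1}V$ is killed by $w$. By (7), we can choose $\lambda\in\mathbb F_p$ so that
$$y=\delta x+\lambda\alpha_1w^{p-1}$$
satisfies $\pi(y)=0$. Note that $wy=\lambda\alpha_1w^p$. The image of $y$ in $\overline V$ lifts to a class $\bar y\in\pi_*\Sigma L$. Let $\epsilon$ be the Spanier–Whitehead adjoint of $\bar y$.

(1) Since $\kappa^3=0$, the element $y_Lw_R^3=y_L(w_L+\kappa)^3$ is a multiple of $(wy)_L=\lambda\alpha_1w_R^p$. So $y\otimes w^3=0$ in $\pi_*(V\otimes W)$.

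The unit map $\Sigma L\to\Sigma L\otimes V$ extends over $\overline V$. Indeed, the obstruction group $\pi_q(L\otimes V)$ vanishes, because $\pi_qV=0$ and $\alpha_1\ne0$ in $\pi_*V$. Apply this extension and then the product $V\otimes W\to W$. We get $\bar y\otimes w^3=0$, which is (1).

(2) The image of $\bar y$ in $Y\otimes\Sigma L$ is zero by the definition of $Y$. So $y=y_0\otimes1$ in $\pi_*(Y\otimes V)$ for some $y_0\in\pi_*Y$. Multiplying by $w$ gives $y_0\otimes w=\lambda\alpha_1w^p$. Applying $1\otimes D$ and Lemma 4.2 gives $by=0$ in $\pi_*(Y\otimes V)$.

The obstruction to the lift in (2) is the image of $b\,\delta x$ in $\pi_*(Y\otimes W_{j-1})$. It vanishes, because $by=0$ and $w^{p-1}=0$ there.

For the last assertion, suppose $\epsilon$ were null on the bottom cell of $K$. Then $\bar y$ would come from $\pi_{p^2q-2}S=0$, so $y$ would come from the sphere. But modulo $(p,v_1,v_2,\dots)$, the class $\langle y\rangle$ reduces to $\pm[t_1^{p^2}]\ne0$, whereas $H^{1,p^2}(BP_*)$ reduces to zero.

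By (7), $\epsilon$ therefore restricts on the bottom cell to a unit multiple of $b^p$. Now apply (1). ∎

For $i<p$, write $\operatorname{Sym}^iZ=(Z^{\otimes i})_{h\Sigma_i}$. It is the symmetric summand of $Z^{\otimes i}$.

**Lemma 5.2.** *Let $\iota:S\to Z$ be a map of spectra. Suppose $\iota\otimes x$ lifts to $\pi_*(Z\otimes W_{c+1})$. Then, for every $T\ge c$, the class $\iota^c\otimes x^T$ lifts to $\pi_*(\operatorname{Sym}^cZ\otimes W_{c+1})$.*

Informally, in the $T$-th power of a triangular matrix of size $c+1$, at most $c$ factors of any term are off the diagonal.

*Proof.* We work with filtered spectra $\cdots\to F^{i+1}\to F^i\to\cdots$ under Day convolution. Let $C_l(M)$ be the filtered spectrum equal to $M$ in degrees at most $l$, and zero above. The unit is $C_0(S)$.

Let $O$ be $S$ in degree $0$ and zero elsewhere. Maps $F\to F'\otimes O$ are the same as graded maps $\operatorname{gr}F\to\operatorname{gr}F'$.

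Let $F$ be the $w$-adic filtration of $W$. Thus $F^i=\Sigma^{i|w|}W_{c+1-i}$ for $0\le i\le c$, with $F^i=W$ for $i\le0$ and $F^i=0$ for $i>c$. By Lemma 4.1, the products $W\otimes F^i\to F^i$ commute up to homotopy with the transition maps. Choose homotopies to obtain a filtered map. By the same lemma, it induces the usual product on each graded piece $\Sigma^{i|w|}W_1$.

Multiplication by the given lift is therefore a filtered map
$$\Sigma^{|x|}F\to Z\otimes F$$
whose associated graded is $\iota\otimes x$.

Let $B$ be the pullback of $C_0(Z)\to Z\otimes O\leftarrow O$. It is zero in positive degrees, $S$ in degree $0$, and $Z$ in negative degrees. The preceding map lifts to a map $\Sigma^{|x|}F\to B\otimes F$, whose graded component along $\operatorname{gr}^0B=S$ is $x$. Iteration gives
$$\Sigma^{T|x|}F\to B^{\otimes T}\otimes F.$$

Compose with $F\to C_c(W)$, and evaluate in degree $0$ on the unit of $W$. We obtain an element of
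$$\pi_*\big((B^{\otimes T})^{-c}\otimes W\big).$$
The map $F\to C_c(W_1)$ factors through $C_0(W_1)$. So the reduction of our element modulo $w$ is the image of $x^T\in\pi_*((B^{\otimes T})^0\otimes W_1)=\pi_*W_1$.

It remains to construct a map $(B^{\otimes T})^{-c}\to\operatorname{Sym}^cZ$ that extends $\iota^c$. Inserting the unit gives $\operatorname{Sym}^cB\to\operatorname{Sym}^{c+1}B$. Since $c+1<p$, this is an equivalence on the graded pieces $\operatorname{gr}^{-i}=\operatorname{Sym}^i(Z/S)$ for $0\le i\le c$. Hence it is an equivalence in degrees at least $-c$. It remains so after tensoring with any power of $B$.

In those degrees we thus have a unital map
$$\operatorname{Sym}^cB\otimes B\to\operatorname{Sym}^{c+1}B\simeq\operatorname{Sym}^cB.$$
Iterating it gives $(B^{\otimes T})^{-c}\to(\operatorname{Sym}^cB)^{-c}=\operatorname{Sym}^cZ$, as required. ∎

**Proposition 5.3.** *There is $z\in\pi_*W$, in stem $6|w|+T|x|+c|b|$, such that $\langle z\rangle$ satisfies the hypothesis of Proposition 3.1.*

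*Proof.* By Lemma 5.1(2), we can apply Lemma 5.2 to $Z=\Sigma^{-|b|}Y$, with $\iota$ equal to $b$ times the unit.

The spectrum $Y/S$ has two cells, both odd-dimensional. So $\operatorname{Sym}^i(Y/S)=0$ for $3\le i<p$. Hence $\operatorname{Sym}^cY\simeq\operatorname{Sym}^2Y$, which is a retract of $Y\otimes Y$ under $S$. We obtain
$$z'\in\pi_*(Y\otimes Y\otimes W)$$
lifting the image of $b^cx^T$.

By (S1), $\epsilon$ lifts to a map $\Sigma^{-2}\nu(\Sigma^2K)\to\nu S$. Let $\widetilde Y$ be its cofiber. By Lemma 5.1(1) and the uniqueness in (S1), $w^3$ extends to a map $\rho$ from a shift of $\widetilde Y$ to $\nu W$. The class $z'$ lifts to $\widetilde Y\otimes\widetilde Y\otimes\nu W$ in filtration $2c$. Define $z$ by applying $\rho$ to both copies of $\widetilde Y$, multiplying, and realizing.

To compute $\varphi\langle z\rangle$, reduce modulo $\tau$, extend scalars to $A_j$, and restrict to $\mathbb G$. We map the resulting image of $\nu W$ to its zeroth homology $A_j$; this respects products.

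Put $M=A_j\otimes_{BP_*}BP_*\Sigma^2K$. It is free on generators of degrees $p^2-1$ and $p^2$. The attaching map of $\widetilde Y$ becomes a class in $H^2(\mathbb G;\operatorname{Hom}(M,A_j))$. This class is zero, because $A_j$ vanishes in degrees $p^2-p-1$ and $p^2-p$. So $\widetilde Y$ becomes $A_j\oplus\Sigma^{-1}M$, and $\rho$ becomes $(v_2^3,\eta)$ with $\eta$ of cohomological degree $1$.

Correspondingly, $z'$ has components $z_0,z_1,z_1',z_2$ of cohomological degrees $2c,\ 2c-1,\ 2c-1,\ 2c-2$. Modulo $v_2$ we have $z_0\doteq v_3^TX_{12}^c$. The restriction of $\langle z\rangle$ is
$$v_2^6z_0\pm v_2^3\eta z_1\pm v_2^3\eta z_1'\pm(\eta\otimes\eta)z_2.$$
In the degrees concerned, $u^{\lfloor p/3\rfloor}=0$ on all these modules. So products of odd classes vanish, and only $v_2^6z_0$ remains. Since $j>6$, the result follows. ∎

## 6. Realizing $X_{34}$

We use extended powers, following Toda and Bruner [BMMS, Chapters IV–VI].

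**Proposition 6.1.** *There is $\zeta\in\pi_*W$, in stem $q(p^3+7p+6)-4$, with*
$$\langle\zeta\rangle\doteq v_2^6X_{12}X_{34}\pmod{h_{01}}.$$

*Proof.* **Step 1: a class with coefficients in $L$.** The integral cocycle $h_{01}X_{23}$ defines a class in $H^{3,p^2+1}(BP_*)$. It is a permanent cycle, since the groups $H^{4+iq,\,p^2+1+i}$ vanish for $i\ge1$ by (2). Put $t=q(p^2+1)$. Choose a synthetic representative and take its extended power:
$$D_p(\Sigma^{-3}\nu S^t)\to\nu S.\tag{9}$$

The endomorphism spectrum of $\nu S$ is $S$. So the functor $Z\mapsto Z\otimes\nu S^{pt}$ from spectra is fully faithful and preserves colimits. The source of (9) thus lies in its image. Realization identifies the corresponding spectrum as $Z=\Sigma^{-pt}D_pS^{t-3}$.

The first three cells of $Z$ have dimensions $-2p-2$, $-2p-1$ and $-4$, and the first two form a mod $p$ Moore spectrum. The third cell is attached by a multiple of $\alpha_1$ on the first, since that class generates the relevant homotopy group. Hence there is a map $\Sigma^{-2p-2}L\to Z$ of degree one on the $(-4)$-cell.

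The reduction of (9) defines the algebraic Steenrod operations. Modulo $p$, the cells of dimensions $-4$ and $-2p-2$ give $\beta P^0$ and $\beta P^1$. The Cartan formula in the cohomology of the Hopf algebra $\mathbb F_p[t_1]$ gives [R, §A1.5]
$$\beta P^0(h_{01}X_{23})\doteq X_{12}X_{34},\qquad \beta P^1(h_{01}X_{23})\doteq X_{12}X_{23}^p.$$

Restrict (9) to $\Sigma^{-2p-2}L\otimes\nu S^{pt}$, dualize $L$, and apply the natural map $L\otimes\nu S\to\nu L$. The reduction of this last map is $BP_*\oplus\Sigma^qBP_*\to BP_*L$, where $\Sigma^q$ is a homological shift. It is the bottom cell inclusion on the first summand and zero on the second.

We obtain $\zeta'\in\pi_{pt-4}L$ with two properties:

- modulo $(p,v_1)$, $\langle\zeta'\rangle\doteq X_{12}X_{34}$ on the bottom cell;
- its top cell projection $\zeta_0\in\pi_*S$ has a synthetic lift of filtration $2p+2$, whose reduction modulo $(\tau,p,v_1)$ is a scalar multiple of $X_{12}X_{23}^p$.

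**Step 2: $w^6\zeta_0=0$ in $\pi_*W$.** By (5), the lift of $w^3\zeta_0$ has zero reduction. Map it to the cofiber of $b^p$ on $\nu W$, where $b$ has filtration $2$. The higher filtrations in its stem have bidegrees
$$(s,N)=(2p+2+iq,\ p^3+4p+3+i),\qquad i\ge1.$$

The reduction of this cofiber is computed from the $E_1$-term (1) modulo $X_{12}^p$. Every $h_{ik}$ or $X_{ik}$ other than $h_{01},h_{02},h_{12},X_{12}$ has internal degree at least $p^2$. Consider a monomial of cohomological degree $s$ in which $X_{12}$ has exponent $l\le p-1$. Its internal degree is at least
$$lp+(s/2-1-l)p^2\ \ge\ p(p-1)+\big(1+i(p-1)\big)p^2\ >\ N.$$
So all these groups vanish. By (S2), $w^3\zeta_0$ is divisible by $b^p$ in $\pi_*W$. Since $w^3b^p=0$ by Lemma 5.1, we get $w^6\zeta_0=0$.

**Step 3: removing $L$.** By Step 2, $w^6\zeta'\in\pi_*(L\otimes W)$ comes from a class $\zeta\in\pi_*W$. The kernel of $H^*(A_j)\to H^*(BP_*L\otimes A_j)$ consists of the multiples of $h_{01}$. This gives the formula for $\langle\zeta\rangle$. ∎

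## 7. Proof of Theorem B

Define
$$f=\delta(b^a\zeta^ez)\in\pi_*V,\qquad \theta=\pi(kf)\in\pi_*S.$$
All filtrations in the next formula are less than $q$. By Lemma 4.2, Proposition 6.1 and the relation $h_{01}^2=0$,
$$\langle\alpha_1b^2kf\rangle\doteq\delta\big(I(E)\langle z\rangle\big).$$
This is nonzero by Propositions 3.1 and 5.3. By (8),
$$\alpha_1k\,D(kf)=-2\alpha_1b^2kf\ne0.$$
Since $D(kf)$ is the image of $\theta$ in $\pi_*V$, we conclude that $\alpha_1\theta\ne0$.

The stem of $\theta$ is $qN-s$, where $(s,N)$ is the sum of the following contributions.

| Factor | $s$ | $N$ |
|---|---|---|
| $z$ | $2c$ | $T(p^2+p+1)+cp+6(p+1)$ |
| $\zeta^e$ | $4e$ | $e(p^3+7p+6)$ |
| $b^a$ | $2a$ | $ap$ |
| $\delta$ | $1$ | $-(c+1)(p+1)$ |
| $k$ | $2$ | $2p+1$ |
| $\pi$ | $2$ | $-1$ |

The sums are those in the statement. ∎

## 8. Choosing the prime

Put $\mu=10^{-6}$. Let $\mathcal P_m$ be the set of primes $p$ with $2\mu\le m/p^5\le3\mu$. For $p\in\mathcal P_m$, put
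$$\xi_i=\frac{m\,p^{i-1}}{p^3-1},\qquad i=0,1,2,3.$$

**Lemma 8.1.** *As $m\to\infty$, the points $(\xi_0,\dots,\xi_3)$, for $p\in\mathcal P_m$, become equidistributed in $(\mathbb R/2\mathbb Z)^4$.*

Estimates of this kind are familiar from work on prime divisors of binomial coefficients; see [Sa].

*Proof.* Put $P=m^{1/5}$. Fix a nonzero vector $(k_0,\dots,k_3)\in\mathbb Z^4$, and let
$$F(x)=\frac{m(k_0+k_1x+k_2x^2+k_3x^3)}{2x(x^3-1)}.$$
By Weyl's criterion, partial summation and the prime number theorem, it suffices to show that
$$\sum\Lambda(x)\exp(2\pi iF(x))=o(P)$$
uniformly over intervals of integers $x\asymp P$. Here $\Lambda$ is the von Mangoldt function.

The Laurent expansion of $F$ at infinity begins with a nonzero multiple of $mx^{-l}$, where $1\le l\le4$. Put $F_r(x)=x^rF^{(r)}(x)$. For each fixed $r$ and for $x\asymp P$,
$$|F_r(x)|\asymp P^{5-l},\qquad |F_r'(x)|\asymp P^{4-l}.\tag{10}$$

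We use van der Corput's derivative test [Ti, Chapter V]. If $|g^{(r)}|\asymp\lambda$ on an interval of length $O(R)$, where $r\ge2$, then
$$\sum\exp(2\pi ig(u))\ll R\lambda^{1/(2^r-2)}+R^{1-2^{2-r}}\lambda^{-1/(2^r-2)}.$$
Suppose that $|g^{(r)}|\asymp GR^{-r}$ for each fixed $r\ge 2$, with $R^{1/2}\le G\le R^{13}$. Choose $r\ge2$ with $R^{-3/2}\le GR^{-r}\le R^{-1/2}$. The test then gives
$$\sum\exp(2\pi ig(u))\ll R^{1-\eta}\tag{11}$$
for an absolute constant $\eta>0$.

Apply Vaughan's identity [IK, Chapter 13] with both cutoffs equal to $P^{1/3}$. Up to factors $P^{o(1)}$, it reduces the problem to two kinds of sums over $uv\asymp P$, with $u\asymp R$.

In a type I sum, $R\gg P^{1/3}$ and the variable $u$ is unweighted. By (10), estimate (11) applies to $g(u)=F(uv)$, with $G=P^{5-l}$.

In a type II sum, $P^{1/3}\ll R\ll P^{2/3}$. Put $R'=P/R$. The Cauchy–Schwarz inequality leads to the phases $g(u)=F(uv)-F(uv')$, with $v,v'\asymp R'$. By (10) and the mean value theorem,
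$$|g^{(r)}|\asymp GR^{-r},\qquad G=P^{5-l}|v-v'|/R'.$$
So (11) applies when $|v-v'|\ge R'P^{-1/4}$. The remaining pairs form a proportion $O(P^{-1/4})$ of all pairs, and we bound their sums trivially.

Both kinds of sum are therefore $O(P^{1-\eta'})$ for some $\eta'>0$. ∎

*Proof of Theorem A.* Let $n$ be large. Put $\sigma=0$ if $n$ is odd and $\sigma=1$ if $n$ is even. Put $m=(n+5+\sigma)/2$.

The element $\alpha_1^\sigma\theta$ of Theorem B lies in stem $n$ exactly when $m=(p-1)(N+\sigma)-(a+c+2e)$. Expanding, this condition is
$$m=\big(T+e(p-1)\big)(p^3-1)+(a+7e+7)p^2-(a+c+2-\sigma)p-(a+9e+5+\sigma).\tag{12}$$

Write $\xi_i=Q_i+\varepsilon_i$, with $Q_i$ the nearest integer. By Lemma 8.1, a proportion of the primes in $\mathcal P_m$ that is bounded away from zero satisfy
$$\begin{gathered}
0.006<\varepsilon_0<0.009,\qquad |\varepsilon_1-8\mu|,\ |\varepsilon_2+11\mu|,\ |\varepsilon_3+10\mu|<\mu/100,\\
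Q_2\equiv0,\qquad Q_3\equiv m+\sigma\pmod2 .
\end{gathered}$$
Fix such a prime. Since $\xi_{i+1}=p\xi_i$ and $p\xi_3=m+\xi_1$, we have integers
$$\begin{aligned}
A&=Q_2-pQ_1=p\varepsilon_1-\varepsilon_2,\\
B&=pQ_2-Q_3=\varepsilon_3-p\varepsilon_2,\\
C&=pQ_3-Q_1-m=\varepsilon_1-p\varepsilon_3.
\end{aligned}$$
They satisfy
$$m=Q_1(p^3-1)+Ap^2-Bp-C,\qquad C-A\equiv\sigma\pmod2.$$
Define integers
$$\begin{gathered}
e=\tfrac12(C-A+2-\sigma),\qquad a=A-7e-7,\qquad c=B-a-2+\sigma,\\
T_1=Q_0-e,\qquad T_0=Q_1-pQ_0+e.
\end{gathered}$$
Then $T+e(p-1)=Q_1$, and (12) holds.

For large $n$, the numbers $e$, $a$ and $c$ lie within $\mu p/10$ of $\mu p$, $\mu p$ and $10\mu p$, respectively. Since $Q_0=m/p^4+O(1)$, we have $0.8\mu p\le T_1\le2.2\mu p$. Finally, $T_0=p\varepsilon_0-\varepsilon_1+e$ lies in $[p/200,p/100]$. So all the hypotheses of Theorem B hold, and $\pi_n(S)_{(p)}\ne0$.

We have $n\equiv-(s+\sigma)\not\equiv-1\pmod q$. So the $p$-primary image of $J$ vanishes in stem $n$, and $p$ divides $|\operatorname{coker}J_n|$.

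The set $\mathcal P_m$ lies in $[11n^{1/5},13n^{1/5}]$. By the prime number theorem it has $\asymp n^{1/5}/\log n$ elements. This proves Theorem A. ∎

All these primes are odd, so by [KM] their product divides $|\Theta_n/bP_{n+1}|$. This proves the Corollary.
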